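\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\OO}{\mathcal O}
\newcommand{\sHom}{R\mathcal Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Topological algebraicity in arbitrary characteristic]
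{Topological algebraicity of singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Mostowski, real and complex analytic singularities are
topologically algebraic. We prove the corresponding statement for the \'etale
topology, away from the residue characteristic, for all excellent singularities,
including those of positive and mixed characteristic. It extends to finite
diagrams of schemes over henselian pairs. The algebraic model can be chosen with
any order of tangency and, over a perfect field, with the same truncated arcs.
If the residue field is algebraically closed, there is also a model coming from a
scheme of finite type over $\Z$. Resolution of singularities is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

Whitney's examples \cite{Wh} show that a non-isolated singularity defined by
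power series need not be isomorphic to an algebraic one. One can still ask for an
algebraic singularity that shares its invariants. There are two lines of work on
this question.

The first concerns the topology of real and complex germs.

\begin{thm}[\cite{Mo}, \cite{BPR}]\label{Mostowski}
Let $\K=\mathbb R$ or $\mathbb C$. Any germ of an analytic subset of $(\K^n,0)$
is carried onto an algebraic germ by a homeomorphism of $(\K^n,0)$.
\end{thm}

Bilski, Kurdyka, Parusi\'nski and Rond \cite{BKPR} showed that the two germs can
have any order of tangency and the same truncated arcs. Adamus and Patel
\cite{AP} preserved the Hilbert--Samuel function as well, and Rond \cite{Ro}
obtained models with algebraic numbers as coefficients.

The second line is commutative algebra, and is valid in any characteristic.
Elkik \cite{El} algebraized isolated singularities. Gabber \cite[Exp.~III]{ILO}
approximated arbitrary schemes over a complete local ring, keeping their normal
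cones along the closed fibre. These results do not compare the topology of a
non-isolated singularity with that of its approximation. The proofs of
Theorem~\ref{Mostowski} do not help in positive or mixed characteristic, because
they rest on Varchenko's isotopy theorem \cite{Va}, and resolution of
singularities is not available as a substitute.

In this paper we prove topological algebraicity in all characteristics. The role
of a homeomorphism is played by the following relation, made precise in
Subsection~\ref{equivalences}. Fix a nonempty set $\LL$ of invertible primes. When
two stratified schemes have the \emph{same type}, corresponding locally closed
unions of strata have the same $\LL$-completed \'etale homotopy type. Moreover,
the derived categories of $\F_\ell$-sheaves, $\ell\in\LL$, that are constructible
along the strata with $\LL$-groups as monodromy groups are equivalent. Over a
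local ring one can take for $\LL$ all the primes other than the residue
characteristic.

For a field or a discrete valuation ring $C$ and $x=(x_1,\dots,x_n)$, let
$C\langle x\rangle$ be the henselization of $C[x]$ at the origin of the closed
fibre. Its closed subschemes are germs of $C$-schemes of finite type.

\begin{thm}\label{Main}
Let $C$ be a field or a complete discrete valuation ring, and let $X_1,\dots,X_r$
be closed subschemes of $\Spec C[[x]]$. For every $m$ there are closed subschemes
$V_1,\dots,V_r$ of $\Spec C\langle x\rangle$ such that:
\begin{enumerate}
\item[(a)] $\Spec C[[x]]$, stratified by the $X_i$, and
$\Spec C\langle x\rangle$, stratified by the $V_i$, have the same type;
\item[(b)] the ideals of $X_i$ and $V_i$ agree modulo the $m$-th power of the
maximal ideal;
\item[(c)] $X_i$ and $V_i$ have the same Hilbert--Samuel function.
\end{enumerate}
\end{thm}

Parts (a) and (b) are a special case of a result that also covers morphisms,
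finite group actions and non-local bases.

\begin{thm}\label{General}
Let $(A,I)$ be a Noetherian henselian pair and $A\to R$ a regular homomorphism.
Assume that $R$ is quasi-excellent of finite dimension, that $(R,IR)$ is
henselian, and that $A/I=R/IR$. For every finite diagram $X$ of stratified
separated $R$-schemes of finite type, and every $m$, there is such a diagram $V$
over $A$ with the following properties:
\begin{enumerate}
\item[(a)] $X$ and $V$ have the same type;
\item[(b)] $X\otimes_R R/I^mR\simeq V\otimes_A A/I^m$.
\end{enumerate}
\end{thm}

Wildly ramified Galois covers can be included in the diagram. Hence, by the
Hochschild--Serre spectral sequence, one can also preserve the cohomology of
finitely many $\F_\ell$-local systems with arbitrary monodromy. If tangency is
not required, the coefficients can be made algebraic too.

\begin{thm}\label{Arith}
Let $k$ be an algebraically closed field and $k_0\subset k$ the algebraic closure
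of its prime field. Let $(C,C_0)$ be $(k,k_0)$ or, if $k$ has characteristic
$p>0$, the pair $(W(k),\Z_{(p)}^{\rm sh})$. Every finite diagram of stratified
separated schemes of finite type over $C[[x]]$ has the same type as such a diagram
over $C_0\langle x\rangle$. For a stratification of $\Spec C[[x]]$, the model can
be taken to be a stratification of $\Spec C_0\langle x\rangle$.
\end{thm}

\begin{cor}\label{Excellent}
Let $\OO$ be a quasi-excellent henselian local ring. With any stratification,
$\Spec\OO$ has the same type as a stratified henselization of a scheme of finite
type over a field or a complete discrete valuation ring. If the residue field is
algebraically closed, it has the same type as a stratified strict henselization of
a scheme of finite type over $\Z$. In particular, only countably many types occur
in the latter case.
\end{cor}

As in \cite{BPR} and \cite{BKPR}, we use Popescu's theorem to put the given object
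into an algebraic family. The main point is an equisingularity criterion that
replaces Varchenko's theorem (Proposition~\ref{criterion}). It says that
constancy of the type can be checked on finitely many regular schemes with normal
crossings divisors. These come from Gabber's local uniformization and are not
proper over the singularity. One finite list has to control all primes, all
sheaves and all cohomological degrees. We obtain it by a nilpotence and trace
argument modelled on Gabber's proof of his finiteness theorem
\cite[Exp.~XIII]{ILO}. The criterion is applied in Section~\ref{SectAlg} to prove
Theorems \ref{Main} and \ref{General}, and in Section~\ref{SectArith} to prove
Theorem~\ref{Arith}. For recent work on related questions see \cite{AHLS} (tame
fundamental groups of rigid spaces) and \cite{HSS} (\'etale homotopy types in
families).

In Section~\ref{SectArcs} we extend the theorem of \cite{BKPR} on arcs to any
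characteristic. For a closed subscheme $Z$ of $\Spec k[[x]]$ or
$\Spec k\langle x\rangle$, let $\mathcal A_m(Z)$ be the set of classes modulo
$t^{m+1}$ of the arcs $\gamma\in(tk[[t]])^n$ lying on $Z$.

\begin{thm}\label{Arcs}
If $C$ is a perfect field, one may require in Theorem~\ref{Main} that
$\mathcal A_m(X_i)=\mathcal A_m(V_i)$ for all $i$.
\end{thm}

We end with an example over $\overline{\F}_p[[t]]$ showing that Theorems
\ref{General} and \ref{Arith} become false if $p$ is allowed in $\LL$
(Remark~\ref{example}). The example is a diagram. We do not know one in the
narrower setting of Theorem~\ref{Main}.

\begin{convention*}
Except in Remark~\ref{example}, the primes in $\LL$ are invertible on all schemes.
The letter $\ell$ denotes an element of $\LL$. An $\LL$-integer is a product of
primes in $\LL$, and an $\LL$-group is a finite group whose order is an
$\LL$-integer. Quasi-excellent rings are Noetherian. Sheaves, stacks and torsors
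are \'etale. Cones are formed in derived $\infty$-categories, so they are
functorial.
\end{convention*}

\section{Preliminaries}

\subsection{Equivalences of stratified schemes}\label{equivalences}
A \emph{stratification} of a Noetherian scheme $X$ is a finite partition into
locally closed subsets. No regularity is required. Finitely many closed subsets
define a stratification, namely the atoms of the Boolean algebra they generate.

An \emph{$\LL$-local system} is a locally constant sheaf of finite-dimensional
$\F_\ell$-vector spaces whose monodromy groups are $\LL$-groups. Let
$\Cons_\ell(X)$ be the category of $\F_\ell$-sheaves that are $\LL$-local systems
on each stratum. It is closed under kernels, cokernels and extensions. Let
$D_\ell(X)\subset D^b(X,\F_\ell)$ be the full subcategory of complexes with
cohomology in $\Cons_\ell(X)$.

Let $f:X'\to X$ be a morphism such that the strata of $X'$ are the inverse images
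of the strata of $X$. We call $f$ an \emph{equivalence} if the following hold.
\begin{enumerate}
\item[(E1)] For every locally closed union of strata $W$ and every $\LL$-group
$G$, pull-back is an equivalence from $G$-torsors on $W$ to $G$-torsors on
$f^{-1}(W)$.
\item[(E2)] The map $\Ext^q_X(F,H)\to\Ext^q_{X'}(f^*F,f^*H)$ is bijective for all
$\ell$, all $q$ and all $F,H\in\Cons_\ell(X)$.
\end{enumerate}
Two stratified schemes have the \emph{same type} if they are joined by a chain of
equivalences, going in either direction. A \emph{finite diagram} is a functor
defined on a finite category. Its arrows need not respect the strata. Two diagrams
have the same type if they are joined by a chain of morphisms of diagrams that are
termwise equivalences.

Let $f$ be an equivalence and $\iota:W\to X$ a locally closed union of strata. By
(E1), $f^{-1}(W)\to W$ induces a bijection on connected components and
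isomorphisms on pro-$\LL$ fundamental groups. Since
$H^q(W,F)=\Ext^q_X(\iota_!\F_\ell,\iota_!F)$, it also induces isomorphisms on the
cohomology of $\LL$-local systems. By \cite[Theorem 4.3]{AM} it is therefore a weak
equivalence on $\LL$-completed \'etale homotopy types. Further,
$f^*:D_\ell(X)\to D_\ell(X')$ is fully faithful by (E2). It is essentially
surjective by (E1), because $D_\ell(X')$ is generated by the extensions by zero of
$\LL$-local systems on strata. Finally, $f^{-1}(W)\to W$ is again an equivalence.

\subsection{Popescu's theorem and models}
If $A\to R$ is a regular homomorphism of Noetherian rings, then $R$ is a filtered
colimit of smooth $A$-algebras \cite{Po}.

Let $R=\varinjlim B$ be any filtered colimit of Noetherian rings. We write
$z:B\to R$ for the canonical maps. A finite diagram $X$ of stratified $R$-schemes
of finite type comes from a \emph{model} $X_B$ over $B$ when $B$ is large, that is,
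far enough in the system. Two models become isomorphic when $B$ is enlarged. The
following properties pass to the models for large $B$ \cite[\S\S8, 9, 17]{EGA}:
equalities of constructible sets, bounds on the dimension of fibres, and being
separated, proper, surjective, \'etale, an open or closed immersion, or finite
locally free of a given degree. For a $B$-scheme $S$ we put $X_S=X_B\times_BS$.

\subsection{Charts}\label{charts}
A \emph{chart} over a ring is an affine scheme $Y$ of finite type together with
functions $u_1,\dots,u_r$ on $Y$. It is \emph{regular at $y$} if $\OO_{Y,y}$ is
regular and the $u_j$ vanishing at $y$ are part of a regular system of parameters.
This property passes to the generizations of $y$. A chart is \emph{regular} if it
is regular at all points. A closed subset of $Y$ is \emph{monomial} if it is the
zero set of a product of some of the $u_j$. For a set $P$ of indices we put
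\[
Y_P=\{u_j=0,\ j\in P\},\qquad Y_P^\circ=Y_P\cap\{u_j\neq0,\ j\notin P\}.
\]
We use the same notation for schemes $N$ over $Y$. Let
\[
\widetilde N_P=\varprojlim_e N_P[u_j^{1/e}:j\notin P],
\]
where $e$ runs over the $\LL$-integers, and let $\widetilde N_P^\circ$ be the part
of $\widetilde N_P$ over $N_P^\circ$. Denote their projections to $N$ by $\rho_P$
and $\rho_P^\circ$.

\begin{lem}\label{purity}
Let $N$ be a strict localization of a chart at a regular point.
\begin{enumerate}
\item If all the $u_j$ vanish at the closed point, then
$\widetilde N_P^\circ\to N_P^\circ$ is the universal pro-$\LL$ cover.
\item $R\rho^\circ_{P*}E=\rho_{P*}E$ for every $\F_\ell$-vector space $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Abhyankar's lemma \cite[XIII 5.3]{SGA1}. For (2), each finite level of
$\widetilde N_P$ is regular, and the $u_j^{1/e}$, $j\notin P$, define a normal
crossings divisor on it. By absolute purity (\cite{Fu}, \cite[Exp.~XVI]{ILO}), the
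cohomology of the complement of this divisor in a strict localization is an
exterior algebra on the Kummer classes of its equations. These classes vanish
higher in the tower.
\end{proof}

\subsection{Gabber's uniformization}
\begin{thm}[Gabber]\label{Gabber}
Let $X$ be an integral scheme of finite type over a quasi-excellent ring $R$. Let
$Z_1,\dots,Z_q\subsetneq X$ be closed subsets and let $\ell\in\LL$. There are
\begin{itemize}
\item a proper surjection $X^1\to X$, with $X^1$ integral, of finite generic
degree prime to $\ell$,
\item an \'etale surjection $\Omega\to X^1$ of finite type,
\item a regular chart $Y$ over $R$ and a factorization $\Omega\to Y\to X$ of
$\Omega\to X$,
\end{itemize}
such that the inverse image of each $Z_i$ in $Y$ is monomial.
\end{thm}

For $q=1$ this is \cite[Introduction, Th\'eor\`eme 2; Exp.~IX]{ILO}, together with
the standard form of coverings by $\ell'$-alterations \cite[Exp.~II, \S3.2]{ILO}.
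To get a chart, cover the regular scheme given there by affine open sets on which
the components of the divisor are principal. Take their disjoint union, and extend
each equation by $1$ to the other open sets. For general $q$, first blow up the
$Z_i$, and then apply the case $q=1$ to their union. A locally principal closed
subset of a normal crossings divisor is a union of its components.

\subsection{Base change and descent}
A scheme is \emph{acyclic} if it is nonempty and connected, all torsors on it
under $\LL$-groups are trivial, and its higher $\F_\ell$-cohomology vanishes for
all $\ell\in\LL$. Besides the usual proper base change theorem, we use the
following facts.
\begin{enumerate}
\item[(B1)] Let $(A,I)$ be a henselian pair, $X$ a proper $A$-scheme and
$X_0=X\otimes A/I$. Restriction from $X$ to $X_0$ preserves the cohomology of
bounded below complexes of torsion sheaves. It also preserves the groupoid of
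sections of a stack in groupoids with ind-finite automorphism sheaves
(\cite[XII]{SGA4}, \cite{Ga}, \cite{HHW}). Such stacks include the stack $BG$ of
torsors under a finite group. They are stable under inverse images and under
direct images by quasi-compact quasi-separated morphisms.
\item[(B2)] Finite \'etale covers satisfy effective descent along proper
surjections of Noetherian schemes \cite[IX 4.12]{SGA1}.
\item[(B3)] Smooth morphisms are locally acyclic. That is, if $N\to S$ is the map
of strict localizations induced by a smooth morphism, then all its geometric
fibres are acyclic \cite[XV 2.1, XVI 1.6]{SGA4}.
\end{enumerate}

\section{An equisingularity criterion}

In this section $R=\varinjlim B$ is a filtered colimit of Noetherian rings, and
$R$ is quasi-excellent of finite dimension. A \emph{test} over $B$ is a pair of
morphisms
\[
S'\longrightarrow S\longrightarrow\Spec B,
\]
where $S'$ and $S$ are Noetherian and strictly local. We denote their closed
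points by $s'$ and $s$. We do not assume that $s'$ maps to $s$. The test is
\emph{adapted} to a chart $Y$ over $B$ if the following hold.
\begin{enumerate}
\item[(A1)] The chart $Y_S$ is regular at all points over $s$.
\item[(A2)] The chart $Y_{S'}$ is regular at all points over $s'$.
\item[(A3)] Let $N$ be a strict localization of $Y_S$ at a point $y$ over $s$. Let
$P$ and $J$ be disjoint sets of indices of functions vanishing at $y$, and let $e$
be an $\LL$-integer. Then $N_P[u_j^{1/e}:j\in J]\times_Ss'$ is acyclic.
\end{enumerate}
If $s'$ maps isomorphically to $s$, then (A3) is automatic, because the scheme in
question is strictly local.

\begin{prop}\label{criterion}
Let $X$ be a stratified separated $R$-scheme of finite type. There is a finite
list of regular charts over $R$ with the following property. For large $B$, and
for every test over $B$ adapted to the models of these charts, the morphism
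$X_{S'}\to X_S$ is an equivalence. If $R$ is local, the closed fibre of each chart
can be taken to be either monomial or the whole chart.
\end{prop}

Call an assertion about tests \emph{controlled} if there is a finite list of charts
that guarantees it in this way. A conjunction of finitely many controlled
assertions is controlled.

\subsection{Comparison along the closed fibre}
Fix a test. For a $B$-scheme $X$ of finite type, let $h:X_{s'}\to X_S$ be the
projection. For $\F_\ell$-sheaves $F,H$ on $X_S$, with $F$ constructible, pull-back
defines
\[
\alpha_X:\ \sHom(F,H)|_{X_s}\longrightarrow
Rh_*\bigl(\sHom(F_{S'},H_{S'})|_{X_{s'}}\bigr)\big|_{X_s}.
\]
Similarly, for an open immersion $j:W\to X$ and an $\LL$-group $G$, there is a
morphism of stacks
\[
\beta_X:\ (j_{S*}BG)|_{X_s}\longrightarrow
h_*\bigl((j_{S'*}BG)|_{X_{s'}}\bigr)\big|_{X_s}.
\]
Both constructions are contravariant in $X$ and compatible with \'etale
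localization. Their stalks at a point depend only on the restriction of the data
to the strict localization $N$ of $X_S$ at that point. The stalk of the target is
obtained by taking sections over $N\times_Ss'$.

If $X$ is proper, apply (B1) over $S$ and over $S'$. It shows that
$R\Gamma(X_s,\alpha_X)$ is the map
\begin{equation}\label{global}
\RHom_{X_S}(F,H)\longrightarrow\RHom_{X_{S'}}(F_{S'},H_{S'}),
\end{equation}
and that $\Gamma(X_s,\beta_X)$ is the pull-back of $G$-torsors from $W_S$ to
$W_{S'}$.

\begin{lem}\label{local}
Suppose that the test is adapted to the chart $Y$. If $F$ and $H$ are $\LL$-local
systems on each $(Y_P^\circ)_S$, then $\alpha_Y$ is an isomorphism. If
$Y\setminus W$ is monomial, then $\beta_Y$ is an equivalence.
\end{lem}

\begin{proof}
Let $N$ be a strict localization of $Y_S$ at a point over $s$. Discard the $u_j$
that are units on $N$.

Let $\mathcal K$ be the class of $\F_\ell$-sheaves on $N$, of any rank, that become
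constant on each $\widetilde N_P^\circ$. It contains $F$ and $H$ by
Lemma~\ref{purity}(1). It is closed under cokernels, since the
$\widetilde N_P^\circ$ are connected. It contains each $\rho_{P*}E$: the restriction
of this sheaf to $N_Q^\circ$ is either zero or the direct image of $E$ from
$\widetilde N_Q^\circ$. Every $H\in\mathcal K$ embeds in
$\bigoplus_P\rho^\circ_{P*}\rho_P^{\circ*}H$, which has the form
$\bigoplus_P\rho_{P*}E_P$. Thus $H$ has a right resolution by such sums, and we may
assume that $H=\rho_{P*}E$.

Let $F_P$ be the value of the constant sheaf $\rho_P^{\circ*}F$, and put
$E'=\Hom(F_P,E)$. By Lemma~\ref{purity}(2) and adjunction,
\[
\sHom(F,H)=\sHom(F,R\rho^\circ_{P*}E)=R\rho^\circ_{P*}E'=\rho_{P*}E'.
\]
The morphism $\rho_P$ is integral, so $\rho_{P*}$ commutes with base change. By (A2),
the same computation is valid on the strict localizations of $N\times_SS'$ at points
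over $s'$. So the stalk of $\alpha_Y$ is the map
$E'\to R\Gamma(\widetilde N_P\times_Ss',E')$. This is an isomorphism by (A3) and
passage to the limit.

Now let $W=\{\prod_{j\in J}u_j\ne0\}$. Put $e=|G|$,
$N^e=N[u_j^{1/e}:j\in J]$ and $\Gamma=\mu_e^J$. A $\Gamma$-equivariant $G$-torsor on
$N^e$ descends over $W$. This defines a morphism from the stack of equivariant
torsors to $j_*BG$. Consider a point at which the chart is regular and exactly the
$u_j$ with $j\in J'\subset J$ vanish. By Abhyankar's lemma, both stalks there are
the groupoid of homomorphisms $\mu_e^{J'}\to G$, with conjugations as arrows. So
the morphism is an equivalence on $N$, and also on $N\times_SS'$ at the points over
$s'$. As $N^e\to N$ is finite, the stalk of $\beta_Y$ is the restriction of
equivariant torsors from $N^e$ to $N^e\times_Ss'$. Both schemes are acyclic. Hence
restriction is an equivalence on torsors, and therefore on equivariant torsors.
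\end{proof}

\subsection{Towers}
Let $X^0$ be an integral stratified proper $R$-scheme. Choose finitely many closed
subsets of $X^0$ such that the strata are Boolean combinations of them. If $R$ is
local, include the closed fibre. Apply Theorem~\ref{Gabber} to those subsets that
differ from $X^0$. Pull the stratification back to $X^1$ and repeat. This gives a
\emph{tower}
\[
\cdots\longrightarrow X^2\longrightarrow X^1\longrightarrow X^0,
\qquad \Omega^i\longrightarrow Y^i\longrightarrow X^{i-1},
\]
where $\Omega^i\to X^i$ is an \'etale surjection and $Y^i$ is a regular chart. All
the generic degrees can be made prime to a given $\ell$. By the dimension
inequality, $\dim X^i\le\dim X^0$.

Take a model of a tower of finite length, and a test adapted to the $Y^i$. Let
$F,H\in\Cons_\ell(X^0_S)$, let $W$ be an open union of strata, and pull these back
through the tower. Every geometric point of $X^i_s$ lifts to $\Omega^i_s$. So
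Lemma~\ref{local} gives the following property.
\begin{enumerate}
\item[$(*)$] On stalks, the transition from $\alpha_{X^{i-1}}$ to $\alpha_{X^i}$
factors through a stalk of $\alpha_{Y^i}$, which is an isomorphism. The transition
from $\beta_{X^{i-1}}$ to $\beta_{X^i}$ factors through a stalk of $\beta_{Y^i}$,
which is an equivalence.
\end{enumerate}

\subsection{Cohomology}
\begin{lem}\label{cohomology}
For every stratified separated $R$-scheme $X$ of finite type, condition
{\rm(E2)} for $X_{S'}\to X_S$ is controlled.
\end{lem}

\begin{proof}
Choose a Nagata compactification, add its boundary as a stratum, and extend the
sheaves by zero. This reduces us to the case where $X$ is proper.

Let $K_X(F,H)$ be the cone of \eqref{global}. It is a triangulated functor of $H$.
For a proper morphism $\pi:X'\to X$, proper base change and adjunction give
\begin{equation}\label{push}
K_{X'}(\pi^*F,H')=K_X(F,R\pi_*H').
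\end{equation}
We use induction on $d=\dim X$, starting from the empty scheme. Write
$X=X'\cup X''$, where $X'$ is a reduced irreducible component and $X''$ is the union
of the others. There is an exact sequence
\[
0\to H\to H_{X'}\oplus H_{X''}\to H_{X'\cap X''}\to0.
\]
By \eqref{push} and induction on the number of components, we may assume that $X$
is integral.

Take a tower of length $2d+1$ over $X^0=X$. Let $\pi:\widetilde X=X^{2d+1}\to X$ be
the projection and $\delta$ its generic degree. Let $\iota:U\to X$ be a dense open
subset over which $\pi$ is finite locally free, and let $Z=X\setminus U$. Both $Z$
and $\pi^{-1}(Z)$ have dimension less than $d$. Our list consists of the charts of
the tower and of those given by induction for $Z$ and $\pi^{-1}(Z)$. Take $B$ so
large that the properties of $\pi$ over $U$ persist and that the fibres of the
$X^i_B$ over $\Spec B$ have dimension at most $d$. Fix an adapted test and
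$F,H\in\Cons_\ell(X_S)$, and consider
\begin{equation}\label{pull}
K_X(F,H)\longrightarrow K_{\widetilde X}(\pi^*F,\pi^*H).
\end{equation}

\emph{The map \eqref{pull} is zero on cohomology.} Let $\mathcal C_i$ be the cone
of $\alpha_{X^i}$. Since $X^i_s$ has dimension at most $d$ over a separably closed
field, the spectral sequence
\[
H^a(X^i_s,\mathcal H^b(\mathcal C_i))\ \Longrightarrow\ H^{a+b}(K_{X^i})
\]
is concentrated in the range $0\le a\le 2d$. By $(*)$, the transition from
$\mathcal C_{i-1}$ to $\mathcal C_i$ is zero on cohomology sheaves. Hence it is zero
on the spectral sequences, and it sends the $a$-th step of the filtration of the
abutment into the $(a+1)$-st. The composite of $2d+1$ transitions is therefore
zero.

\emph{If $\ell\nmid\delta$, the map \eqref{pull} is injective on cohomology.} By
induction, the cones on $Z$ and $\pi^{-1}(Z)$ vanish. So neither side of
\eqref{pull} changes when $H$ is replaced by $\iota_!\iota^*H$. By \eqref{push}, the
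map then becomes
\[
K_X(F,\iota_!\iota^*H)\longrightarrow K_X(F,\iota_!\pi_*\pi^*\iota^*H).
\]
The trace of the finite locally free morphism $\pi^{-1}(U)\to U$
\cite[XVII 6.2.3]{SGA4}, divided by $\delta$, gives a left inverse.

So our list controls (E2) for all $\ell\nmid\delta$. Only finitely many primes of
$\LL$ remain. For each of them, repeat the argument with a tower whose degree is
prime to it.
\end{proof}

\subsection{Coverings}
\begin{lem}\label{coverings}
Let $W$ be a separated $R$-scheme of finite type. The assertion that $W_{S'}\to W_S$
induces an equivalence on $G$-torsors, for all $\LL$-groups $G$, is controlled.
\end{lem}

\begin{proof}
Let $T_1,T_2$ be $G$-torsors on $W_S$. The direct image of $\F_\ell$ from the finite
\'etale $W_S$-scheme $\mathrm{Isom}(T_1,T_2)$ is an $\LL$-local system. Its $H^0$ is
preserved under the conditions of Lemma~\ref{cohomology}, so base change to $S'$ is
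bijective on the open and closed subsets of $\mathrm{Isom}(T_1,T_2)$. The same holds
for $W_S$. Isomorphisms $T_1\to T_2$ are the open and closed subsets of degree one
over $W_S$. Thus full faithfulness is controlled, for every $W$.

Now let $W_0$ be a reduced irreducible component of $W$. Let $X^0$ be an integral
compactification of $W_0$, stratified by $W_0$ and its complement. Take a tower of
length $3$ over $X^0$, and let $W_0^3\subset X^3$ be the inverse image of $W_0$. Fix
a test adapted to the tower, and a $G$-torsor $T$ on $W_{S'}$. We claim that the
pull-back of $T$ to $(W_0^3)_{S'}$ comes from $(W_0^3)_S$.

The torsor $T$ defines a section $\tau$ of the target of each $\beta_{X^i}$. Let
$\mathcal F_i$ be the stack on $X^i_s$ of pairs $(\sigma,\varphi)$, where $\sigma$
is a local section of the source of $\beta_{X^i}$ and
$\varphi:\beta_{X^i}(\sigma)\to\tau$ is an isomorphism. By $(*)$, the transition
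from $\mathcal F_{i-1}$ to $\mathcal F_i$ factors on each stalk through a groupoid
equivalent to a point. We use this three times.
\begin{itemize}
\item The stalks of $\mathcal F_1$ are nonempty. Choose objects of $\mathcal F_1$
on an \'etale covering of $X^1_s$.
\item Their images in $\mathcal F_2$ are locally isomorphic on the overlaps. Choose
local isomorphisms.
\item Any two arrows of $\mathcal F_2$ with the same source and target become equal
in $\mathcal F_3$. So the images of the chosen isomorphisms glue, and they satisfy
the cocycle condition.
\end{itemize}
Hence $\mathcal F_3$ has a global section. As $X^3$ is proper, this proves the
claim.

Let $W'$ be the disjoint union of the $W_0^3$ over all components $W_0$. It is
proper and surjective over $W$. Enlarge the list of charts so that full
faithfulness holds for $W$, $W'\times_WW'$ and $W'\times_WW'\times_WW'$. By the
claim, $T|_{W'_{S'}}$ comes from a torsor $T'$ on $W'_S$. By full faithfulness, its
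descent datum comes from a descent datum on $T'$. By (B2), $T'$ descends to a torsor
on $W_S$ whose pull-back is $T$.
\end{proof}

\noindent\textit{Proof of Proposition \ref{criterion}.} Apply
Lemma~\ref{cohomology} to $X$, and Lemma~\ref{coverings} to each of the finitely
many locally closed unions of strata. All the charts come from towers, so their
closed fibres are as stated.\qed

\section{Algebraic approximation}\label{SectAlg}

Let $A\to R$ be as in Theorem~\ref{General}. By flatness, $A/I^m=R/I^mR$ for all
$m$. Write $R=\varinjlim B$ with $B$ smooth over $A$. Since $(A,I^m)$ is henselian,
the map $B\to R/I^mR$ lifts to an $A$-algebra homomorphism \cite{El}
\begin{equation}\label{zeta}
\zeta:B\longrightarrow A,\qquad \zeta\equiv z \pmod{I^mR}.
\end{equation}
We write $X_\zeta$ for the base change of a model $X_B$ along $\zeta$. The next
lemma is a variant of Gabber's approximation results \cite[Exp.~III]{ILO}. We need
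it for the total space of the family as well as for its members.

\begin{lem}\label{persistence}
Let $Y$ be a regular chart over $R$. If $B$ is large and $\zeta$ satisfies
\eqref{zeta} with $m\ge2$, then the charts $Y_B$ and $Y_\zeta$ are regular at all
points of their common closed subscheme $Y\otimes_RR/IR$.
\end{lem}

\begin{proof}
Write $Y=\Spec R[\xi]/(f)$, where $\xi$ is a finite set of variables, and choose an
exact sequence
\[
R[\xi]^a\xrightarrow{\ M\ }R[\xi]^b\xrightarrow{\ f\ }R[\xi].
\]
For large $B$, the matrices $f$ and $M$ lift to $B[\xi]$ with $fM=0$, and
$Y_B=\Spec B[\xi]/(f)$.

The $R$-algebra $D=B\otimes_AR$ is smooth. The maps $z$ and $\zeta$ define two
sections of $\Spec D\to\Spec R$. Let $y$ be a point of $Y\otimes R/IR$, and let $O$
be the local ring of $D[\xi]$ at $y$. Near the image of $y$, choose \'etale
coordinates $\tau=(\tau_1,\dots,\tau_c)$ of $D$ over $R$ that vanish on the section
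$z$. Locally the two sections are defined by $\tau=0$ and by $\tau=w$, where
$w_i=\zeta(\tau_i)\in I^2R$.

The module $\Tor_1^O(O/f,O/\tau)$ is the module of relations among the $f_i$ modulo
$\tau$, divided by the relations that lift to $O$. The former is generated by the
columns of $M$, which lift. So this module vanishes. It is the first Koszul
homology of $\tau$ on $O/f$, and therefore $\tau$ is a regular sequence on $O/f$.

Let $u$ be the list of those functions of the chart that vanish at $y$. The ring
$O/(f,\tau)=\OO_{Y,y}$ is regular, and $u$ is part of a regular system of parameters
in it. Hence $O/f$ is regular, and $(\tau,u)$ is part of a regular system of
parameters in $O/f$. The $w_i$ lie in the square of the maximal ideal, so the same
is true of $(\tau-w,u)$. Thus the charts $Y_B\otimes_AR$ and $Y_\zeta\otimes_AR$ are
regular at $y$.

These charts are flat over $Y_B$ and $Y_\zeta$. Regularity descends along flat local
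homomorphisms, and so does linear independence modulo the square of the maximal
ideal.
\end{proof}

\noindent\textit{Proof of Theorem \ref{General}.} We may assume that $m\ge2$. Take
the charts given by Proposition~\ref{criterion} for all the terms of the diagram.
Choose $B$ large enough for that proposition, for Lemma~\ref{persistence}, and for
the diagram to have a model. Choose $\zeta$ as in \eqref{zeta} and put $V=X_\zeta$.
Then (b) holds.

Let $B^h$ be the henselization of $B$ along the kernel of $B\to A/I$. Both $z$ and
$\zeta$ extend to $B^h$, which gives morphisms of diagrams
\begin{equation}\label{zigzag}
X\longrightarrow X_{B^h}\longleftarrow V.
\end{equation}
For a geometric point of $\Spec A/I$, let $S_R$, $S$ and $S_A$ be the corresponding
strict localizations of $R$, $B^h$ and $A$. They have the same residue field. By
Lemma~\ref{persistence}, the tests $S_R\to S$ and $S_A\to S$ are adapted to our
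charts. So $X_{S_R}\to X_S$ and $X_{S_A}\to X_S$ are termwise equivalences.

It remains to globalize. Consider one term of the diagram, sheaves $F,H$ as in
(E2) on its model over $B^h$, and a locally closed union of strata $W$. Over each of
the rings $R$, $B^h$ and $A$, form the derived direct image of $\sHom(F,H)$, and the
direct image of the stack $BG$ from $W$. Restrict them to $\Spec A/I$. By the
previous paragraph, the maps induced by \eqref{zigzag} between these restrictions
are equivalences on all stalks. By (B1), the restrictions have the same global
sections as the direct images themselves. Hence both morphisms in \eqref{zigzag}
satisfy (E1) and (E2).\qed

\medskip
Note that this proof works for every sufficiently large $B$, and then for every
$\zeta$ congruent to $z$ modulo $I^2R$.

\medskip
\noindent\textit{Proof of Theorem \ref{Main}.} The ring $A=C\langle x\rangle$ is
excellent, so $A\to R=C[[x]]$ is regular. Let $I$ be the maximal ideal of $A$, and
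apply the preceding proof to $\Spec R$. Its model is $\Spec B$, stratified by models
$X_{i,B}$ of the $X_i$. The subschemes $V_i=X_{i,\zeta}$ satisfy (a) and (b).

For (c), choose exact sequences $R^{a_i}\to R^{b_i}\to R$ with cokernels $\OO(X_i)$,
and take $B$ so large that they lift to complexes over $B$ defining the $X_{i,B}$.
Applying $\zeta$ gives complexes that are congruent to the original ones modulo
$I^m$. By \cite[\S3]{CdJ}, if a complex is congruent to an exact one modulo a
sufficiently high power of the maximal ideal, then their cokernels have isomorphic
associated graded modules. So it suffices to increase $m$.\qed

\section{Models with algebraic coefficients}\label{SectArith}

\noindent\textit{Proof of Theorem \ref{Arith}.} Put $R=C[[x]]$ and
$A=C_0\langle x\rangle$, with maximal ideals $\m$ and $\m_0$. The map $C_0\to C$ is
regular, and hence so is $A\to R$. Write $R=\varinjlim B$ with $B$ smooth over $A$.
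Take the charts given by Proposition~\ref{criterion} for the terms of the diagram.

Each of these charts $Y\subset\Spec R[\xi]$ is a regular subscheme of a regular
scheme. So it is covered by finitely many open sets $\{d_\nu\ne0\}$, on each of which
it is defined by equations $f_\nu=(f_{\nu,1},f_{\nu,2},\dots)$ with the following
property.
\begin{enumerate}
\item[(J)] At each point $y\in Y$ with $d_\nu(y)\neq0$, the $f_{\nu,i}$ and the
$u_j$ vanishing at $y$ are linearly independent in the Zariski cotangent space of
$\Spec R[\xi]$.
\end{enumerate}
Here the $u_j$ have been lifted to polynomials. Fix $B$ large enough for
Proposition~\ref{criterion} and for a model of the diagram, and such that each $Y_B$
is covered by the sets $\{d_\nu\ne0\}$ and defined there by $f_\nu$. Let
$Z\subset\Spec B$ be the reduced closure of the image of the closed point of
$\Spec R$. It is an integral variety over $k_0$ whose function field lies in $k$.

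\smallskip
\emph{Step 1: a dense open subset of $Z$.} The closed fibre of a chart $Y$ is, as a
set, $\bigcup_{P\in\mathcal P}Y_P$, where $\mathcal P$ either consists of singletons
or is $\{\emptyset\}$. For $P\in\mathcal P$, the scheme $Y_P$ is regular and is
supported in the closed fibre, so it is a smooth $k$-scheme. Consequently the
following conditions hold over $k$.
\begin{enumerate}
\item[(S1)] The fibre of $Y_B$ is the union of the fibres of the $(Y_B)_P$,
$P\in\mathcal P$.
\item[(S2)] For $P\in\mathcal P$ and $Q$ disjoint from $P$, the map
$(u_j)_{j\in Q}:(Y_B)_P\to\mathbb A^Q$ is smooth along its zero set.
\end{enumerate}
They descend to the function field of $Z$. Therefore they hold, for all our charts,
after base change to some dense open subset $Z^\circ\subset Z$.

\smallskip
\emph{Step 2: choice of a section.} We have $R/\m^2=\mathbf R(k)$ and
$A/\m_0^2=\mathbf R(k_0)$, where $\mathbf R$ is a ring scheme over the prime field
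whose underlying scheme is an affine space. Indeed, $R/\m^2$ is $k\oplus k^n$ or
$W_2(k)\oplus k^n$. Consider the following assertion.
\begin{quote}
There is an $A$-algebra homomorphism $B\to\mathbf R(k)$ whose reduction is a point
of $Z^\circ(k)$, and for which (J) holds at every $k$-point of the resulting closed
fibre of each chart.
\end{quote}
This makes sense, because (J) at such a point $y$ depends only on the coefficients
modulo $\m^2$. Explicitly, if $\tilde y$ lifts $y$ to $\mathbf R(k)$, the class of a
polynomial $g$ vanishing at $y$ is given by $g(\tilde y)\in\m/\m^2$ and by
$(\partial g/\partial\xi)(y)$. So the assertion is a first order statement about the
field $k$, with parameters in $k_0$. It is true, as the reduction of $z$ shows. By
elimination of quantifiers for algebraically closed fields, it is also true for
$k_0$.

Since $B$ is smooth and $A$ is henselian, the resulting homomorphism $B\to A/\m_0^2$
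lifts to $\zeta:B\to A$. Let $b\in Z^\circ(k_0)$ be its reduction. By (J), each chart
$Y_\zeta$ is regular at the closed points of its closed fibre. Linear independence in
the cotangent space of $\Spec A[\xi]$ implies linear independence in that of the
regular scheme $\Spec B[\xi]$. So $Y_B$ is regular at these points too. By
generization, both charts are regular along the whole fibre over $b$.

Let $S$ be the strict localization of $\Spec B$ at $b$. We have shown that the test
$\Spec A\to S$ is adapted to our charts. Hence $X_\zeta\to X_S$ is a termwise
equivalence.

\smallskip
\emph{Step 3: specialization.} The generic point of $Z$ lies in the image of $S$, and
$R$ is strictly henselian. So $z$ lifts to a morphism $S'=\Spec R\to S$. This test
satisfies (A1) by Step 2, and (A2) because our charts are regular over $R$.

Let $M=N_P[u_j^{1/e}:j\in J]\times_Ss'$ be as in (A3). The point $s'$ maps into $Z$.
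By (S1), $M$ is the union of its closed subschemes $M_{P'}$, where $P'$ runs over the
elements of $\mathcal P$ such that $(Y_B)_{P'}$ contains $y$. There is at least one
such $P'$. Up to nilpotents, any intersection of these subschemes has the form
\[
N_{P''}[u_j^{1/e}:j\in J\setminus P'']\times_Ss',
\]
where $P''$ contains an element of $\mathcal P$. By (S2), the scheme
$(Y_Z)_{P''}[u_j^{1/e}:j\in J\setminus P'']$ is smooth over $Z$ at the point above
$y$. So all these intersections are acyclic, by (B3).

A finite union of closed subschemes is acyclic if they and all their intersections
are acyclic. This follows by induction on their number, using the Mayer--Vietoris
sequence and the gluing of sections of a torsor. Thus (A3) holds.

We obtain termwise equivalences $X\to X_S\leftarrow X_\zeta$. If $X=\Spec R$, we can
take $X_B=\Spec B$, and then $X_\zeta=\Spec A$.\qed

\medskip
\noindent\textit{Proof of Corollary \ref{Excellent}.} Apply
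Proposition~\ref{criterion} to the constant system $B=\OO$. The map
$\OO\to\widehat\OO$ is regular, so it preserves regular charts. Hence the induced
test between the strict henselizations is adapted. The last paragraph of the proof
of Theorem~\ref{General} shows that $\Spec\widehat\OO\to\Spec\OO$ is an equivalence.
(This step is a form of the Fujiwara--Gabber theorem, cf.\ \cite[Exp.~XX]{ILO}.)

By Cohen's structure theorem, $\Spec\widehat\OO$ is a closed subscheme of some
$\Spec C[[x]]$. Add its complement as a stratum, apply Theorem~\ref{General} or
Theorem~\ref{Arith} with the model $\Spec B$, and restrict the equivalences to the
closed subscheme. The ring $C_0\langle x\rangle$ is a strict henselization of a ring
of finite type over $\Z$. It is countable and Noetherian, so it has only countably
many ideals.\qed

\section{Proof of Theorem \ref{Arcs}}\label{SectArcs}

We keep the notation of the proof of Theorem~\ref{Main}, with $C=k$ a perfect field.
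Let $\m$ be the maximal ideal of $R=k[[x]]$. For an arc $\gamma$ and an ideal
$\fa\subset R$, let $\ord_\gamma\fa$ be the least order in $t$ of $f(\gamma)$,
$f\in\fa$. We use Greenberg's argument \cite{Gr}, observing that it involves only
finitely many identities in $R$.

\begin{lem}\label{Greenberg}
Let $\fa\subset R$ be an ideal with a model $\fa_B$. For large $B$ and every $m$
there is an integer $c$ with the following property. If $\zeta:B\to R$ is a
homomorphism congruent to $z$ modulo $\m^c$, and $\ord_\gamma\fa\ge c$, then
$\zeta(\fa_B)$ vanishes on some arc congruent to $\gamma$ modulo $t^{m+1}$.
\end{lem}

\begin{proof}
We use Noetherian induction. For $\fa=R$ take $c=1$. If $\fa\ne R$ is not prime,
there are ideals $\fa_1,\fa_2\supsetneq\fa$ with $\fa_1\fa_2\subset\fa$. Let
$c_1,c_2$ be their constants, and arrange that $\fa_B\subset\fa_{i,B}$. Then
$c=c_1+c_2$ works, because $\ord_\gamma\fa_i\geq c_i$ for at least one $i$.

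Let $\fa$ be prime, of height $q$. Since $k$ is perfect, the Jacobian criterion
\cite[Theorem 30.10]{Ma} gives $f_1,\dots,f_q\in\fa$, a $q\times q$ minor
$\Delta\notin\fa$ of $\partial f/\partial x$, and $g\notin\fa$ with
$g\fa\subset(f)$. Let $c_1$ be the constant of $\fa_1=\fa+(g\Delta)$. Lift $f$ and
$g$ to $B$ in such a way that $g\fa_B\subset(f)$, and arrange that
$\fa_B\subset\fa_{1,B}$. Put $c=2c_1+m+1$.

If $\ord_\gamma(g\Delta)\ge c_1$, apply the lemma to $\fa_1$. Otherwise both
$g(\gamma)$ and $\Delta(\gamma)$ have order less than $c_1$. The corresponding
Jacobian minor of $\zeta(f)$ is congruent to $\Delta$ modulo $\m^{c-1}$, so its order
on $\gamma$ is less than $c_1$. The order of $\zeta(f)$ on $\gamma$ is at least $c$.
Newton's lemma gives an arc $\gamma'\equiv\gamma$ modulo $t^{c-c_1}$ on which
$\zeta(f)$ vanishes. We have $\zeta(g)(\gamma')\equiv g(\gamma)\not\equiv0$ modulo
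$t^{c_1}$. Hence $\zeta(\fa_B)$ vanishes on $\gamma'$.
\end{proof}

Take $B$ large enough for the proof of Theorem~\ref{Main} and for
Lemma~\ref{Greenberg}, applied to the ideals $\fa_i$ of the $X_i$. Let $c$ be the
largest of their constants, and choose $\zeta$ congruent to $z$ modulo $\m^c$ as
well. Apply the lemma to $z$ and to $\zeta$. It shows that $\mathcal A_m(X_i)$ and
$\mathcal A_m(V_i)$ are both the set of truncations of the arcs $\gamma$ with
$\ord_\gamma\fa_i\ge c$. This proves Theorem~\ref{Arcs}.

\begin{rem}\label{example}
At the residue characteristic, fundamental groups of diagrams have continuous
moduli. Let $k=\overline\F_p$, $R=k[[t]]$ and $K=R[1/t]$. Take an elliptic curve over
$R$ with supersingular closed fibre and ordinary generic fibre $E$. The group
$E_1\subset E(K)$ of points that reduce to the origin is an uncountable
$\Z_p$-module, so it contains a point $Q$ of infinite order. For $a\in\Z_p$, let
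$\mathcal D_a$ be the diagram formed by $E\to\Spec K$ and its three sections $0$, $Q$
and $aQ$. We claim that the \'etale fundamental groupoids of $\mathcal D_a$ determine
$a$.

The kernel of $\pi_1(E)\to\pi_1(\Spec K)$ is abelian. Its pro-$p$ part is
$\Pi=\varprojlim\ker\mathrm v^i$, where $\mathrm v^i:E^{(p^i)}\to E$ is the iterated
Verschiebung. The difference between the splittings defined by a point $Q'$ and by $0$
is the Kummer class
\[
\kappa(Q')\in\varprojlim H^1(K,\Pi/p^i\Pi).
\]
The map $\kappa$ is additive, and its $i$-th component is killed by $p^i$. So it is
$\Z_p$-linear on $E_1$.

It is also injective on $E_1$. Indeed, suppose that $Q'\in E_1$ and $\kappa(Q')=0$.
Then $Q'=\mathrm v^i(Q_i)$ with $Q_i\in E^{(p^i)}(K)$, for every $i$. On the closed
fibre $\mathrm v$ is purely inseparable. So $Q_i$ reduces to the origin, and the
linear coefficient of $\mathrm v$ in formal parameters is divisible by $t$. Each
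application of $\mathrm v$ therefore raises the $t$-adic order of the parameter, and
$Q'=0$.

Thus $a$ is the only element of $\Z_p$ such that $\kappa(aQ)=a\kappa(Q)$, which
proves the claim. Over the countable ring $k\langle t\rangle$ there are only countably
many finite diagrams of schemes of finite type. So for all but countably many $a$, no
such diagram has the same fundamental groupoids as $\mathcal D_a$.
\end{rem}

\end{document}
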